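\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Det}{{\mathcal{D}et}\,}

\begin{document}

\title[A universal critical exponent]{A universal critical exponent for the Monge-Amp\`ere equation and for isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the relative $h$-principle for $\C^{1,\alpha}$ isometric immersions has a sharp threshold $\alpha_*(n,k)$, which depends only on the dimension and the codimension. The principle holds below $\alpha_*$ for all source and target manifolds, and fails above $\alpha_*$ whenever a strictly short immersion exists. The Monge-Amp\`ere system has the same threshold, for every smooth right hand side. We also show that Nash's iteration reaches every exponent below $\alpha_*$, so that no other method can prove a better relative $h$-principle. The value of $\alpha_*(2,1)\in[1/3,2/3]$ is left open.
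\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

This paper concerns the passage from flexibility to rigidity for $\C^{1,\alpha}$ solutions of the Monge-Amp\`ere equation:
\begin{equation}\label{MA}
\Det\nabla^2v:=-\tfrac12\,\mathrm{curl}\,\mathrm{curl}\,(\nabla v\otimes\nabla v)=f\qquad\mbox{in }\Omega\subset\R^2,
\end{equation}
and for $\C^{1,\alpha}$ isometric immersions. Lewicka and Pakzad \cite{LP} proved that solutions of (\ref{MA}) are dense in $\C^0$ when $\alpha<1/7$, and that they are developable when $f=0$ and $\alpha>2/3$. These results parallel the ones for surfaces in $\R^3$ \cite{Nash,Kuiper,CDS}. In both problems the flexibility exponent was later raised to $1/5$ \cite{DIS,CS1} and then to $1/3$ \cite{CHI,CHI2}. The problem of finding the critical exponent is posed in \cite{LP}. For isometric immersions the value $1/2$ has been conjectured, see \cite{Gromov2,DI}.

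This problem takes for granted that there is a single critical exponent. A priori, the exponent could depend on $f$, on the curvature or on the topology, and it could be different for (\ref{MA}) and for isometric immersions. It could also be larger than anything that convex integration can reach. We exclude all these possibilities for the relative form of the $h$-principle, in every dimension and codimension.

\subsection{The two systems and their adapted subsolutions.}
Fix $n\ge2$ and $k\ge1$. For an $\R^k$-valued field $v$ and an $\R^n$-valued field $w$ of $n$ variables, we denote:
$$T(v,w)=\tfrac12(\nabla v)^T\nabla v+\sym\nabla w.$$
By a \emph{problem} we mean an equation $\D(u)=0$, where the deficit $\D(u)$ is of one of two types.
\begin{itemize}
\item[(II)] $(M,g)$ and $(\mathcal N,\bar g)$ are smooth Riemannian manifolds without boundary, of dimensions $n$ and $n+k$. The map $u:M\to\mathcal N$ is an immersion, and $\D(u)=\frac12(g-u^*\bar g)$.
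\item[(VK)] $M\subset\R^n$ is an open set with the Euclidean metric $g$. The unknown is $u=(v,w)$, and $\D(u)=A+\langle b,v\rangle-T(v,w)$. Here $A$ and $b$ are smooth symmetric matrix fields, with entries in $\R$ and $\R^k$ respectively.
\end{itemize}
For $b=0$, the von K\'arm\'an system (VK) is the weak form of the Monge-Amp\`ere system \cite{L}. On simply connected planar domains, with $k=1$, it is equivalent to (\ref{MA}) for $f=-\mathrm{curl}\,\mathrm{curl}\,A$.

A $\C^1$ map with $\D(u)\ge0$ is a \emph{subsolution}. A \emph{strict} subsolution is a smooth one with $\D(u)>0$. We write $\rho=(\tr\D(u))^{1/2}$ and $Z=\{\rho=0\}$. For $\alpha\in(0,1)$, a subsolution is called \emph{$\alpha$-adapted} if $u\in\C^{1,\alpha}_{loc}(M)\cap\C^\infty(M\setminus Z)$ and, in $M\setminus Z$:
\begin{equation}\label{adapted}
\D(u)\ge\frac{\rho^2}{\kappa}g,\qquad |\nabla^{i+1}u|\le C\rho^{1-i/\alpha},\qquad|\nabla^i\D(u)|\le C\rho^{2-i/\alpha}\qquad\forall i=1,2.
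\end{equation}
Here $\kappa$ is a constant, and $C$ is bounded on compact subsets of $M$. In the case (VK), pointwise bounds on $\nabla^{i+1}u$ always refer to the component $v$ only. This notion is a variant of the adapted short immersions of Cao and Sz\'ekelyhidi \cite{CS2,CS3}. The relative $h$-principle asks for a solution which agrees with $u$ on the set $Z$, where the equation already holds.

Our main result is:

\begin{theorem}\label{main}
There exists $\alpha_*=\alpha_*(n,k)\in(0,1]$ such that the following holds for every problem of type (II) or (VK).
\begin{itemize}
\item[(i)] Let $0<\alpha<\alpha_*$. For every $\alpha$-adapted subsolution $u$ and every continuous $\eta:M\to(0,\infty)$, there is $\bar u\in\C^{1,\alpha}_{loc}(M)$ with:
$$\D(\bar u)=0\ \mbox{ in }M,\qquad\bar u=u\ \mbox{ on }Z,\qquad\dist(\bar u,u)<\eta.$$
\item[(ii)] Let $\alpha_*<\alpha<1$, and assume that a strict subsolution exists. Then there is an $\alpha$-adapted subsolution $u$ such that no $\C^{1,\alpha}_{loc}$ solution agrees with $u$ on $Z$. The set $Z$ consists of a convergent sequence of points and its limit.
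\end{itemize}
\end{theorem}

Suppose, for example, that the relative $h$-principle holds at an exponent $\alpha$ for the system $T(v,w)=0$ on a disc, that is for $\Det\nabla^2v=0$. Then the Nash-Kuiper theorem holds at every smaller exponent, for every surface and every three-dimensional target. Conversely, the relative $h$-principle for the round sphere in $\R^3$ yields flexibility of (\ref{MA}) at every smaller exponent and for every smooth $f$. No estimate on the solutions is assumed in either implication.

\subsection{Convex integration reaches the critical exponent.}
Given $\gamma>0$, we say that a \emph{$\gamma$-stage exists} if there are a positive definite matrix $G_0$ and constants $\theta_0,C>0$, $J\in\mathbb N$ with the following property. For every $\sigma\ge1$ and all smooth $A,b$ on $\R^n$ satisfying:
$$\|A-G_0\|_0\le\theta_0,\qquad\|\nabla A\|_J+\|b\|_J\le1,$$
there exist $v,w\in\C^2(\R^n)$ with:
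\begin{equation}\label{stagedef}
\|v\|_1+\|w\|_1\le C,\quad\ \|v\|_2+\|w\|_2\le C\sigma^\gamma,\quad\ \|A+\langle b,v\rangle-T(v,w)\|_0\le\frac C\sigma.
\end{equation}
This is a rescaled version of the condition (STA0) of Inauen and Lewicka \cite{IL}. The construction in \cite{LP} corresponds to $\gamma=3$.

\begin{theorem}\label{complete}
There holds:
$$\alpha_*(n,k)=\sup\Big\{\frac1{1+2\gamma};\ \mbox{a $\gamma$-stage exists}\Big\}.$$
\end{theorem}

The closest earlier result is in \cite{IL}. It states that (STA0) implies flexibility of (VK), and of (II) on contractible Euclidean domains, also for H\"older metrics. Cao and Sz\'ekelyhidi \cite{CS3} carried the schemes of \cite{CDS,DIS} over to compact manifolds, and they expected the same to be possible for any improved scheme. Daniel and Hornung \cite{DH} deduced flexibility of (VK) from the quantitative statement in \cite{CDS}. Each of these transfers starts from a construction with estimates.

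The main new point here is the converse: the mere existence of solutions in one problem forces the existence of a stage. Our passage from local to global is also independent of how the stage is built. The known stages therefore give:

\begin{corollary}\label{cor}
We have $\frac13\le\alpha_*(2,1)\le\frac23$. Moreover, $\alpha_*(n,k)\ge\frac{k}{k+n(n+1)}$, and $\alpha_*(n,k)=1$ for $k\ge\frac{n(n-1)}2+1$.
\end{corollary}

\subsection{Rigidity versus flexibility.}
Theorem \ref{main} falls short of solving the problem posed in \cite{LP}, in two respects. We do not compute $\alpha_*(2,1)$, so we neither prove nor disprove that it equals $1/2$. Also, what we show to fail above $\alpha_*$ is the relative $h$-principle. We do not prove that all flat solutions are then developable, or that density fails when no values are prescribed on $Z$.

We can show, however, that the threshold of developability is common to the two systems. As in \cite{LP}, a map on a planar domain is \emph{developable} if each point either has a neighbourhood where the map is affine, or lies on a segment of constancy of its gradient that reaches the boundary at both ends.

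\begin{theorem}\label{rigid}
For every $\alpha\in(0,1)$ the following are equivalent.
\begin{itemize}
\item[(i)] All $\C^{1,\alpha}$ solutions of $\Det\nabla^2v=0$ are locally developable.
\item[(ii)] All $\C^{1,\alpha}$ isometric immersions of planar domains into $\R^3$ are locally developable.
\end{itemize}
\end{theorem}

We outline the proof of Theorem \ref{main}. At small scales every problem converges to the model system $T(V,W)=0$. In section \ref{sec_unif} we insert a sequence of model subsolutions into a single adapted subsolution, with the deficit vanishing on a net of points in each of them. The gliding hump argument, familiar from the Banach-Steinhaus theorem, then gives a uniform H\"older bound for the model. The nets force the solutions to stay close to the subsolutions, and this allows us to cut them off. In section \ref{sec_stage} a bounded number of rounds of such local replacements produces a stage on any manifold, with only a logarithmic loss.

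\subsection{Notation.}
The norm in $\C^i$ is denoted by $\|\cdot\|_i$, the H\"older seminorm by $[\,\cdot\,]_\alpha$, and $B_R=B(0,R)$. A \emph{pair} is a field $(V,W)$ with values in $\R^k\times\R^n$, defined on a subset of $\R^n$. Its \emph{deficit} is $D=-T(V,W)$, and for pairs we write $\rho^2=\tr D$. Constants $C,c>0$ may change from line to line. They may always depend on $n,k,\alpha,\kappa$.

\section{The model system - preliminary results.}

We denote $(V,W)\oplus(\phi,\psi)=(V+\phi,\,W+\psi-(\nabla V)^T\phi)$. A direct calculation gives:
\begin{equation}\label{oplus}
T\big((V,W)\oplus(\phi,\psi)\big)=T(V,W)+T(\phi,\psi)-\langle\nabla^2V,\phi\rangle.
\end{equation}
Given an affine map $l$ with gradient $a$, the substitution:
\begin{equation}\label{symm}
(V,W)\mapsto\big(V-l,\ W+a^TV-\tfrac12a^Tl\big)
\end{equation}
preserves $T$. It also preserves the increment $(\phi,\psi)$ between two pairs. For $E=\sym\nabla W$ we have:
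\begin{equation}\label{christ}
\partial_i\partial_jW_m=\partial_iE_{jm}+\partial_jE_{im}-\partial_mE_{ij}.
\end{equation}
In particular, every affine symmetric matrix field is the symmetric gradient of a quadratic polynomial.

We use Korn's inequality in $W^{1,2n}\subset\C^0$. On a ball $B$ of radius $r$, it implies that $W$ differs from an infinitesimal rigid motion by at most $Cr\|\sym\nabla W\|_{L^\infty}$. If $z_0,\ldots,z_n\in B$ are affinely independent, it also yields:
\begin{equation}\label{korn}
\|W\|_{W^{1,2n}(B)}\le C\Big(\|\sym\nabla W\|_{L^{2n}(B)}+\sum_i|W(z_i)|\Big),
\end{equation}
where $C$ depends on $B$ and on a lower bound for the volume of the simplex.

\begin{lemma}\label{holder}
Let $\ell\ge0$ be a Lipschitz function. Assume that $|F|\le K\ell^\alpha$, and that $[F]_\alpha\le K$ on each ball $B(x,c\ell(x))$. Then $[F]_\alpha\le CK$, where $C$ depends on $c$ and on the Lipschitz constant of $\ell$.
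\end{lemma}
\begin{proof}
If $|x-y|\ge c\ell(x)$, then $\ell(x)+\ell(y)\le C|x-y|$, and the first assumption applies.
\end{proof}

The next statement is the classical $\C^1$ stage. For (II) see \cite{Nash,Kuiper} and \cite[2.4.9]{Gromov}, and for (VK) see \cite{LP,L}. One writes $\chi^2G$ as a locally finite sum of compactly supported rank-one tensors and adds a fast corrugation for each of them. The term $\langle b,v\rangle$ is harmless, since the corrugations are small in $\C^0$.

\begin{lemma}\label{NK}
Let $u$ be a strict subsolution. Let $\chi$ be a smooth function and $G$ a smooth positive definite tensor with $\chi^2G<\D(u)$. For every continuous $\eta>0$ there is a strict subsolution $\tilde u$, equal to $u$ outside $\supp\chi$, such that:
$$|\D(\tilde u)-\D(u)+\chi^2G|<\eta\qquad\mbox{and}\qquad\dist(\tilde u,u)<\eta.$$
\end{lemma}

We now describe the blow-up. Given a smooth subsolution $u$, a point $p\in M$ and numbers $\varepsilon,r>0$, the \emph{$(\varepsilon,r)$-chart of $u$ at $p$} represents any nearby map $\tilde u$ by a pair $(V,W)$, as follows.

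In the case (II), take normal coordinates at $p$ and at $u(p)$ in which $\nabla u(p)=(P,0)$, with $P$ symmetric and positive definite. Then write:
$$\tilde u(rx)=r\big(x+\varepsilon^2W(x),\ \varepsilon V(x)\big).$$
In the case (VK), translate $p$ to $0$. Let $l$ be the first order Taylor polynomial of $v$ at $0$, and let $a=\nabla l$. Let $w_p$ be the quadratic polynomial such that $\sym\nabla w_p$ is the first order Taylor polynomial of $A+\langle b,l\rangle-\frac12a^Ta$, and which has the same value and the same skew part of the gradient at $0$ as $w$. Then write:
$$\tilde v(rx)=l(rx)+\varepsilon rV(x),\qquad\tilde w(rx)=w_p(rx)-\varepsilon r\,a^TV(x)+\varepsilon^2rW(x).$$
In both cases, the pair representing $u$ itself has $V(0)$, $\nabla V(0)$ and $W(0)$ equal to zero, and $\nabla W(0)$ symmetric.

\begin{lemma}\label{chart}
Fix $R,\Lambda\ge1$. Let $(V,W)$ represent a smooth map $\tilde u$, and let $\hat D(x)=\varepsilon^{-2}\D(\tilde u)(rx)$. With all norms taken on $B_R$, the following holds as $\varepsilon\to0$ and $r/\varepsilon\to0$.
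\begin{itemize}
\item[(i)] If $\|V\|_3+\|W\|_3\le\Lambda$, then $\|\hat D+T(V,W)\|_2=o(1)$.
\item[(ii)] If $\|V\|_3\le\Lambda$, and in the case (II) also $\varepsilon\|W\|_3\le\Lambda$, then:
$$\|\nabla^2W\|_1\le C\big(\|\nabla\hat D\|_1+\|V\|_3^2\big)+o(1).$$
\end{itemize}
The required smallness of $\varepsilon$ does not depend on $p$, and for (VK) it suffices that $\varepsilon$ stays bounded. The required smallness of $r/\varepsilon$ is uniform when the $1$-jet of $u$ at $p$ stays in a compact set.
\end{lemma}
\begin{proof}
In normal coordinates a metric is Euclidean up to quadratic terms. Hence, in the case (II):
\begin{equation}\label{exp}
\hat D=-T(V,W)-\frac{\varepsilon^2}2(\nabla W)^T\nabla W+\frac{r^2}{\varepsilon^2}F\Big(x,\frac{\tilde u(rx)}r,\nabla\tilde u(rx)\Big),
\end{equation}
where $F$ and its derivatives are locally bounded, uniformly in $r$. In the case (VK):
\begin{equation}\label{exp2}
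\hat D=-T(V,W)+\frac r\varepsilon\langle b(rx),V\rangle+\frac{r^2}{\varepsilon^2}F(x).
\end{equation}
This gives (i). For (ii), apply (\ref{christ}) to these formulas. The quadratic term in (\ref{exp}) contributes at most $C\varepsilon\Lambda\|\nabla^2W\|_1$, which is absorbed in the left hand side.
\end{proof}

Finally, we need mollification at a variable scale.

\begin{lemma}\label{smooth}
Let $(V,W)\in\C^{1,\alpha}_{loc}\times W^{1,2n}_{loc}$ be a pair on $\R^n$ with deficit $D$. Let $G$ be a matrix field, $\mu$ a positive function, $K>0$ and $\delta\in(0,1)$. Assume that $h=(\delta\mu/K)^{1/\alpha}$ is $\frac1{100}$-Lipschitz, and that for all $x$:
$$[\nabla V]_\alpha\le C_0K,\qquad|D-G(x)|\le C_0\delta^2\mu(x)^2\quad\mbox{a.e. in }B(x,5h(x)).$$
Then there is a smooth pair $(\tilde V,\tilde W)=(V,W)\oplus(\phi,\psi)$, with deficit $\tilde D$, such that:
\begin{equation}\label{sm}
\begin{split}
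&|\tilde D-G|\le C\delta^2\mu^2,\qquad|\nabla^{i+1}\tilde V|\le C_i\mu h^{-i},\qquad|\nabla^i\tilde D|\le C_i\mu^2h^{-i}\quad\forall i\ge1,\\
&[\nabla\tilde V]_\alpha\le CK,\qquad|\phi|+h|\nabla\phi|\le C\mu h,\qquad|\psi|\le C\mu^2h.
\end{split}
\end{equation}
The constants depend on $C_0$ but not on $\delta$. Assume in addition that $(V,W)$ is smooth in an open set $O$, and that there:
$$|\nabla^{i+1}V|\le C_0\delta\mu h^{-i},\qquad|\nabla^iD|\le C_0\delta^2\mu^2h^{-i}\qquad\forall i=1,2.$$
Then one can have (\ref{sm}) for $i=1,2$, together with $(\tilde V,\tilde W)=(V,W)$ at all $x$ such that $B(x,5h(x))\subset O$.
\end{lemma}
\begin{proof}
Take a partition of unity $\{\chi_\nu\}$ subordinate to balls $B^\nu=B(x_\nu,h(x_\nu))$ of bounded overlap, with $|\nabla^i\chi_\nu|\le C_ih^{-i}$ (see \cite[section 1.4]{H}). Let $(V_\nu,W_\nu)$ be the mollification of $(V,W)$ by a radial kernel at the scale $h(x_\nu)$, and set:
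$$(\tilde V,\tilde W)=\sum_\nu\chi_\nu(V_\nu,W_\nu).$$

Fix $x$, and evaluate $\mu$ and $h$ at $x$. The construction commutes with (\ref{symm}), so we may assume that $V(x)=0$ and $\nabla V(x)=0$. In $B(x,5h)$ we then have $|\nabla V|\le C\delta\mu$ and $|\sym\nabla W+G(x)|\le C\delta^2\mu^2$. By Korn's inequality, $|W-l|\le C\delta^2\mu^2h$ there, for an affine map $l$ with $\sym\nabla l=-G(x)$. Consequently, on each $B^\nu$ containing $x$:
\begin{equation}\label{pieces}
|\nabla^iV_\nu|\le C_i\delta\mu h^{1-i},\qquad|\nabla^i(W_\nu-l)|\le C_i\delta^2\mu^2h^{1-i}\qquad\forall i\ge0.
\end{equation}
The same bounds hold at $x$ for $(\tilde V,\tilde W)$, and they imply the pointwise estimates in (\ref{sm}). The H\"older estimate follows from Lemma \ref{holder} applied to $\nabla\phi$.

For the last assertion, take $(V_\nu,W_\nu)=(V,W)$ whenever $B^\nu\subset O$. Then (\ref{pieces}) holds for $i\le3$, by the assumed bounds, by (\ref{christ}) and by interpolation.
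\end{proof}

\section{From existence to a uniform bound.}\label{sec_unif}

Fix $\alpha\in(0,1)$. A \emph{$(\kappa,K)$-block} is a smooth pair $(V,W)$ on $\R^n$ with $\rho>0$, which equals $(0,-\Lambda x)$ outside a compact set for some $\Lambda>0$, and which satisfies:
\begin{equation}\label{block}
\begin{split}
&D\ge\frac{\rho^2}\kappa\Id,\qquad[\nabla V]_\alpha\le K,\\
&|\nabla^{i+1}V|\le\rho\ell^{-i},\qquad|\nabla^iD|\le\rho^2\ell^{-i}\quad\forall i=1,2,\qquad\mbox{where }\ \ell=(\rho/K)^{1/\alpha}.
\end{split}
\end{equation}
Note that $|\nabla\ell|\le C$, and that a $(\kappa,K)$-block is also a $(\kappa,K')$-block for every $K'\ge K$. The following property of the model system will link all problems to each other.

\smallskip
\begin{itemize}
\item[$(U_\alpha)$] For every $\kappa$ there is $C$ such that, for every $(\kappa,K)$-block $(V,W)$ and every ball $B$, there exists $(\bar V,\bar W)=(V,W)\oplus(\phi,\psi)\in\C^{1,\alpha}(B)\times W^{1,2n}(B)$ satisfying in $B$:
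$$T(\bar V,\bar W)=0,\quad\ [\nabla\bar V]_\alpha\le CK,\quad\ |\phi|+\ell|\nabla\phi|\le C\rho\ell,\quad\ |\psi|\le C\rho^2\ell.$$
\end{itemize}

\begin{proposition}\label{unif}
Consider any one problem which has a strict subsolution. Assume that each of its $\alpha$-adapted subsolutions, whose set $Z$ is a convergent sequence with its limit, agrees on $Z$ with a $\C^{1,\alpha}_{loc}$ solution. Then $(U_\alpha)$ holds.
\end{proposition}
\begin{proof}
Fix $\kappa$. Replacing $(V,W)$ by $(V/K,W/K^2)$, it suffices to consider $K=1$. Below, $C$ may depend on the problem, but not on the block or on $B$.

\smallskip
{\bf 1. Making the deficit vanish on a net.} Let a block and a ball $B$ be given. Choose $c_0$ so that $\rho$ and $\ell$ vary by at most a factor of $2$ on each ball $B(x,c_0\ell(x))$. Take a maximal family of disjoint balls $B(z,c_1\ell(z))$, where $c_1\ll c_0$. Each $B(x,c_0\ell(x))$ then contains $n+1$ centres spanning a simplex of volume at least $c\ell(x)^n$. Let $B'$ be a ball containing $B(x,c_0\ell(x))$ for all $x\in B$. We call the finitely many centres in $B'$ the \emph{pins}.

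Fix a pin $z$, evaluate $\rho$ and $\ell$ at $z$, and write:
$$D(z+y)=G+G_1(y)+\mathcal O(\rho^2|y|^2/\ell^2),\qquad\mbox{with }G_1\mbox{ linear}.$$
Let $f$ be the homogeneous quadratic polynomial with $\sym\nabla f=G_1$. Let $\zeta$ be a smooth nondecreasing function with $\zeta(s)=s^2$ for $s\le\frac12$ and $\zeta(s)=1$ for $s\ge1$. Near each pin define:
$$W^\sharp(z+y)=W(z+y)+(1-\zeta(s))\big(Gy+f(y)\big),\qquad s=\frac{\langle Gy,y\rangle^{1/2}}{c_2\rho\ell}.$$
For small $c_2$ these modifications have disjoint supports. Also, $W^\sharp=W$ at the pins. For $s\le1$, the deficit of $(V,W^\sharp)$ is:
$$D^\sharp=\zeta(s)G+s\zeta'(s)\frac{Gy\otimes Gy}{\langle Gy,y\rangle}+\mathcal O(c_2\rho^2s^2).$$
We fix $c_2$ so small that $cs^2\rho^2\Id\le D^\sharp\le Cs^2\rho^2\Id$. Moreover, $|\nabla^iD^\sharp|\le Cs^{2-i}\rho^2\ell^{-i}$ for $i=1,2$. Since $\alpha<1$, we obtain on $\R^n$ away from the pins, with $\rho_\sharp^2=\tr D^\sharp$:
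\begin{equation}\label{sharp}
D^\sharp\ge c\rho_\sharp^2\Id,\qquad|\nabla^{i+1}V|\le C\rho_\sharp^{1-i/\alpha},\qquad|\nabla^iD^\sharp|\le C\rho_\sharp^{2-i/\alpha}\qquad\forall i=1,2.
\end{equation}

\smallskip
{\bf 2. Insertion.} Suppose that $(V,W^\sharp)=(0,-Hx)$ outside a compact set, where $H>0$. Suppose also that a sequence of smooth subsolutions is represented in $(\varepsilon_j,r_j)$-charts by pairs converging in $\C^3_{loc}$ to $(0,-Hx)$, where $\varepsilon_j\to0$ and $r_j/\varepsilon_j\to0$. Add to these pairs the compactly supported field $(V,W^\sharp+Hx)$. By Lemma \ref{chart} (i), the rescaled deficit becomes $\hat D=D^\sharp+o(1)$ in $\C^2$.

Next, near each pin $z$, add to the second component a fixed cut-off of $Sy+f_z(y)$, where $S$ is symmetric and $f_z$ is homogeneous quadratic. By (\ref{christ}), (\ref{exp}) and (\ref{exp2}), the $1$-jet of $\hat D$ at $z$ depends on $(S,f_z)$ through a linear isomorphism plus a term which is $o(1)$ in $\C^1$. So we can choose $(S,f_z)=o(1)$ for which this jet vanishes. Then:
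$$|\nabla^i(\hat D-D^\sharp)|\le o(1)\,\dist(\cdot,\mathrm{pins})^{2-i}\qquad\forall i=0,1,2.$$
For large $j$ the modified map is therefore a smooth subsolution. In the modified region its deficit vanishes exactly at the pins, and (\ref{sharp}) holds for it with constants independent of the block.

\smallskip
{\bf 3. The background.} Fix $p_0\in M$. Apply Lemma \ref{NK} with $\chi=1$ to a strict subsolution. For a small positive function $d$, it gives strict subsolutions with deficits $\frac dj(g+\mathcal O(1/j))$. Take $\varepsilon_j^2=d(p_0)/j$ and $r_j$ sufficiently small. In the corresponding charts at $p_0$, these maps converge to $(0,-x)$. We apply Steps 1 and 2 to the pair $(0,-x)$, with a single pin at $0$, and we fix one large $j$. This gives a smooth subsolution $u_0$ with $Z=\{p_0\}$ and $\D(u_0)\ge c\rho^2g$, whose $\rho$ is comparable to $\dist(\cdot,p_0)$ near $p_0$. In particular, $u_0$ is $\alpha$-adapted.

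Choose points $p_j\to p_0$, different from $p_0$, such that $\D(u_0)/\rho^2$ at $p_j$ converges to a matrix $H_0>0$. We subject every block to the substitution:
$$(V,W)\mapsto\big(V(H_0^{1/2}x),\ H_0^{1/2}W(H_0^{1/2}x)\big).$$
It changes the constants by fixed factors, and we undo it at the end. The block now equals $(0,-\Lambda H_0x)$ near infinity. Set:
$$\varepsilon_j=\rho(p_j)/\Lambda^{1/2},\qquad r_j=\varepsilon_j^{1/\alpha}.$$
We have $r_j/\varepsilon_j\to0$, the map $u_0$ is smooth, and $|\nabla\D(u_0)|\le C\rho$ near $p_0$. By Lemma \ref{chart} (ii), the pairs representing $u_0$ in its charts at $p_j$ converge in $\C^3_{loc}$ to $(0,-\Lambda H_0x)$.

Step 2 now gives subsolutions $u_j$, which differ from $u_0$ only in a ball about $p_j$ of radius $o(\dist(p_j,p_0))$. We claim that for large $j$, in fixed coordinates near $p_0$ and $u_0(p_0)$:
\begin{equation}\label{hump}
[\nabla(u_j-u_0)]_\alpha\le C,\quad\mbox{and (\ref{adapted}) holds for $u_j$ near $p_0$ with uniform constants.}
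\end{equation}
Indeed, $\varepsilon_jr_j^{-\alpha}=1$ and $\varepsilon_jr_j^{-i}=\varepsilon_j^{1-i/\alpha}$. So (\ref{sharp}) and $[\nabla V]_\alpha\le C$ scale to the required bounds. The component $W^\sharp$ carries an extra factor $\varepsilon_j$, so its contribution is negligible once $j$ is large in terms of the block.

\smallskip
{\bf 4. The gliding hump.} We claim that there is $C_1$ with the following property. For every block and every ball $B$, and for infinitely many $j$, there is a solution $\bar u_j$ on the ball corresponding to $B'$, which agrees with $u_j$ at the pins and has $[\nabla\bar u_j]_\alpha\le C_1$.

Suppose not. For each $m\in\mathbb N$ there are then a block and a ball such that, for all large $j$, no such solution has seminorm at most $m$. Choose indices $j_m\to\infty$ for which this failure and (\ref{hump}) occur, and for which the balls involved are disjoint. Perform all these modifications of $u_0$ at once. By (\ref{hump}), the result is an $\alpha$-adapted subsolution. Its set $Z$ consists of $p_0$ and of the pins, which accumulate only at $p_0$. By assumption, it agrees on $Z$ with a solution whose seminorm near $p_0$ is finite. For large $m$ this is a contradiction.

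\smallskip
{\bf 5. Passing to the limit.} Fix a block and a ball $B$, and let $(\bar V_j,\bar W_j)$ represent $\bar u_j$. The map $\bar u_j-u_j$ vanishes at the pins and its gradient has bounded seminorm. Hence $|\nabla(\bar u_j-u_j)|\le C'\varepsilon_j$, where $C'$ may depend on the block and on $B$. It follows that $\bar V_j$ is bounded in $\C^{1,\alpha}(B')$, that $[\nabla\bar V_j]_\alpha\le C$, and that $\varepsilon_j|\nabla\bar W_j|\le C'$. By (\ref{exp}) or (\ref{exp2}):
$$|T(\bar V_j,\bar W_j)|\le C'\varepsilon_j|\nabla\bar W_j|+o(1).$$
So (\ref{korn}) shows that $\bar W_j$ is bounded in $W^{1,2n}(B')$. Along a subsequence we obtain a limit $(\bar V,\bar W)=(V,W)\oplus(\phi,\psi)$. It satisfies $T(\bar V,\bar W)=0$ and $[\nabla\bar V]_\alpha\le C$, and $\phi,\psi$ vanish at the pins.

Let $x\in B$. The pins in $B(x,c_0\ell(x))$ and the bound $[\nabla\phi]_\alpha\le C$ yield $|\nabla\phi|\le C\ell^\alpha=C\rho$ and $|\phi|\le C\rho\ell$ on that ball. By (\ref{oplus}):
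$$\sym\nabla\psi=D+\langle\nabla^2V,\phi\rangle-\tfrac12(\nabla\phi)^T\nabla\phi=\mathcal O(\rho^2).$$
The rescaled inequality (\ref{korn}) gives $|\psi|\le C\rho^2\ell$, which completes the proof.
\end{proof}

\section{The $\C^{1,\alpha}$ approximations - a `step' and a `stage'.}\label{sec_stage}

Throughout this section we assume $(U_\alpha)$. The parameter $\tau\in(0,e^{-1})$ measures the reduction of the deficit, and $L=\log(1/\tau)$. Constants denoted by $C$ do not depend on $\tau$.

The first result takes the place of a corrugation. It reduces the deficit in one ball to the order $\tau$, at the cost of a factor $L$ in the H\"older bound.

\begin{proposition}\label{step}
Let $\theta\in(0,\frac13)$, and let $(V,W)$ be a $(\kappa,K)$-block with $\rho\le K$ in $B_2$. There is a $(2\kappa,C(\theta)LK)$-block, equal to $(V,W)$ outside $B_{7/4}$, whose deficit satisfies:
$$(1-\theta)mD\le\tilde D\le(1+\theta)mD.$$
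Here $m$ is a scalar function with:
\begin{equation}\label{m}
\frac{\tau}{\tau+\rho^2}\le m\le1\quad\mbox{in }\R^n,\qquad m\rho^2\le2\tau(1+\rho^2)\quad\mbox{in }B_1.
\end{equation}
\end{proposition}
\begin{proof}
{\bf 1.} Let $\delta>0$ be a small constant. Set $K'=\delta^{-2}LK$ and $\ell'=(\rho/K')^{1/\alpha}$, so that $\ell'\le\delta^2\ell/L$. We regard $(V,W)$ as a $(\kappa,K')$-block and apply $(U_\alpha)$ in $B_2$. This gives $(\phi,\psi)$ with:
\begin{equation}\label{pp}
\begin{split}
&T(\phi,\psi)=D+\langle\nabla^2V,\phi\rangle,\qquad[\nabla\phi]_\alpha\le CK',\\
&|\phi|+\ell'|\nabla\phi|\le C\rho\ell',\qquad|\psi|\le C\rho^2\ell'.
\end{split}
\end{equation}
Take $\chi\in\C_c^\infty(B_{3/2},[0,1])$ equal to $1$ in $B_1$, and define $t$ and $m$ by:
$$1-t=\frac{\tau+\tau^\chi\rho^2}{\tau+\rho^2},\qquad m=1-t^2.$$
Then $0\le t<1$, $\supp t\subset B_{3/2}$, and (\ref{m}) holds. Since $\ell\le1$ in $B_2$, we also have:
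\begin{equation}\label{t}
|\nabla^it|\le Cm\,(L/\ell)^i\qquad\forall i=1,2.
\end{equation}

\smallskip
{\bf 2. Cutting off.} Define:
$$(V',W')=(V,W)\oplus\big(t\phi,\ t^2\psi-\tfrac12t|\phi|^2\nabla t\big).$$
By (\ref{oplus}) and (\ref{pp}), the deficit of this pair is:
$$D'=mD+t(1-t)\langle\nabla^2V,\phi\rangle-2t\sym(\psi\otimes\nabla t)+\tfrac12t|\phi|^2\nabla^2t.$$
In view of (\ref{t}), each error term contains the factor $m$. We get:
\begin{equation}\label{Dp}
|D'-mD|\le Cm\rho^2\frac{L\ell'}\ell\le C\delta^2m\rho^2.
\end{equation}
Lemma \ref{holder}, applied to $\nabla(t\phi)$ with the function $\ell'$, gives $[\nabla V']_\alpha\le CK'$.

\smallskip
{\bf 3. Mollification.} We apply Lemma \ref{smooth} to $(V',W')$, with the constant $K'$ and with:
$$G=mD,\qquad\mu^2=m\rho^2,\qquad O=\R^n\setminus\bar B_{3/2}.$$
Here $h\le\ell'$, so by (\ref{t}) we have $|\nabla h|\le ChL/\ell\le C\delta^2$. For the same reason, $G$ oscillates by at most $C\delta^2\mu^2$ on each ball $B(x,5h(x))$. Together with (\ref{Dp}), this verifies the main assumptions of the lemma. The assumptions in $O$ follow from (\ref{block}), since $h\le\delta^2\ell$.

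For small $\delta$, the resulting pair equals $(V,W)$ outside $B_{7/4}$. It satisfies $|\tilde D-mD|\le C\delta^2m\rho^2$. We fix $\delta$ so that $C\kappa\delta^2\le\theta$. The remaining estimates in (\ref{sm}) show that the pair is a $(2\kappa,CK'/\delta)$-block.
\end{proof}

We now turn to an arbitrary problem. Let $U\subset M$ be open, and let $D_0$ be a smooth tensor on $U$ with $D_0\ge\rho_0^2g/\kappa$, where $\rho_0^2=\tr D_0>0$. Let $r_0$ be a positive function on $U$. For constants $q<1<\lambda$ we put:
$$\varepsilon_j=q^{j/2}\rho_0,\qquad r_j=\lambda^{-j}r_0.$$
We say that a smooth map $u$ on $U$ is \emph{of level $j$} if:
\begin{equation}\label{level}
\tfrac12q^jD_0\le\D(u)\le2q^jD_0,\quad\ |\nabla^{i+1}u|\le\varepsilon_jr_j^{-i},\quad\ |\nabla^i\D(u)|\le\varepsilon_j^2r_j^{-i}\quad\forall i=1,2.
\end{equation}
We require the following quantities to be small:
\begin{equation}\label{small}
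\rho_0,\qquad\mathrm{Lip}\,r_0,\qquad\frac{r_0|\nabla D_0|+r_0^2|\nabla^2D_0|}{\rho_0^2},\qquad\frac{r_0}{\mathrm{inj}_U},\qquad\frac{r_0}{\rho_0}.
\end{equation}
Here $\mathrm{inj}_U$ is the injectivity radius of $(U,g)$. The first four thresholds depend only on $\tau$ and $\kappa$, and for (VK) it is enough that $\rho_0$ be bounded. The last threshold also depends, locally uniformly, on the $1$-jet of $u$, as in Lemma \ref{chart}. None of them depends on $j$.

\begin{proposition}\label{stage}
There are $N=N(n)$ and $C$ such that the following holds for all small $\tau$, with:
\begin{equation}\label{ql}
q=40\kappa\tau,\qquad\lambda=CL^{(N+1)/\alpha}\tau^{-1/(2\alpha)}.
\end{equation}
Let $u$ be of level $j$, and let the quantities (\ref{small}) be sufficiently small. Then there is a map $\tilde u$ of level $j+1$ such that, in local coordinates:
\begin{equation}\label{incr}
|\nabla^i(\tilde u-u)|\le C(\tau)\,\varepsilon_jr_j^{1-i}\qquad\forall i=0,1,2.
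\end{equation}
For the component $w$ in (VK), the last constant is multiplied by $1+|\nabla v|$.
\end{proposition}
\begin{proof}
We write $\varepsilon=\varepsilon_j$ and $r=r_j$, and assume that $q\le\frac14$. Since $\lambda q^{1/2}\ge1$, we have $r/\varepsilon\le r_0/\rho_0$. By $o(1)$ we denote quantities which, for fixed $\tau$, tend to zero together with (\ref{small}).

\smallskip
{\bf 1. Covering.} Take a maximal family of disjoint balls $B(p,r(p)/3)$ in $U$. At the scale $r$, the metric is almost Euclidean and the functions $r,\varepsilon$ are almost constant. So the balls $B(p,r(p))$ cover $U$. Moreover, the centres can be divided into $N=N(n)$ classes, so that the balls $B^p=B(p,2r(p))$ are disjoint within each class. We put $R=5N+3$.

At each centre $p$ we use the $(\varepsilon(p),r(p))$-chart of $u$, on the ball $B_{R+2}$. We measure maps by their \emph{reduced deficit} $\D-q^{j+1}D_0$. In the chart, the rescaled tensor $q^{j+1}D_0$ equals $S+o(1)$ in $\C^2$, for a constant matrix $S$. We add $Sx$ to the component $W$ of every pair. With this convention, Lemma \ref{chart} holds for the reduced deficit. By (\ref{level}) and Lemma \ref{chart}, the pair representing $u$ satisfies:
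\begin{equation}\label{std}
\|V\|_3+\|W\|_3\le C,\qquad D\ge\frac1{5\kappa}\Id\qquad\mbox{in }B_{R+2}.
\end{equation}

\smallskip
{\bf 2. The induction.} We construct smooth maps $u=u^0,u^1,\ldots,u^N$. The map $u^\nu$ is obtained from $u^{\nu-1}$ by modifications compactly supported in the balls $B^p$ of class $\nu$. Let $D^\nu$ be the reduced deficit of $u^\nu$, and set:
$$\varrho_\nu^2=\varepsilon^{-2}\tr D^\nu,\qquad K_\nu=(C_2L)^{\nu+1},\qquad\ell_\nu=(\varrho_\nu/K_\nu)^{1/\alpha},\qquad\theta=\frac1{10N}.$$
For a large constant $C_2$, the following will hold.
\begin{itemize}
\item[(a)] $|\nabla^{i+1}u^\nu|\le\varepsilon\varrho_\nu(r\ell_\nu)^{-i}$ and $|\nabla^iD^\nu|\le\varepsilon^2\varrho_\nu^2(r\ell_\nu)^{-i}$ for $i=1,2$.
\item[(b)] $(1-3\theta)m_\nu D^{\nu-1}\le D^\nu\le(1+3\theta)m_\nu D^{\nu-1}$ for a function $m_\nu\le1$. Also, $\varrho_\nu^2\ge\frac14\min\{\varrho_{\nu-1}^2,\tau\}$ everywhere, and $\varrho_\nu^2\le20\tau$ in the balls $B(p,r(p))$ of class $\nu$.
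\item[(c)] In its own chart, each modification has $\C^3$ norm at most $C(\tau)$. The gradient of its first component has $\alpha$-seminorm at most $K_\nu$.
\end{itemize}
For $\nu=0$, statement (a) follows from (\ref{level}), which also gives $\frac14q^jD_0\le D^0\le2q^jD_0$. Hence (b) implies, at every round:
\begin{equation}\label{range}
4^{-N-1}\tau\le\varrho_\nu^2\le4,\qquad D^\nu\ge\frac{\varepsilon^2\varrho_\nu^2}{32\kappa}\,g.
\end{equation}

\smallskip
{\bf 3. Extension to a block.} Let $p$ be of class $\nu$. To use Proposition \ref{step}, we must extend the restriction of $u^{\nu-1}$ to $B^p$ to a block. We cannot simply cut it off, as its deficit may already be very small near $\partial B^p$. Instead, we discard the distant modifications.

Call a ball $B^{p'}$ of class $\nu'<\nu$ \emph{relevant} if $\dist(p,p')\le5(\nu-\nu')r(p)$. If a ball meets $B^p$ or a relevant ball, and belongs to an earlier class than that ball, then it is itself relevant. So we can perform on $u$, in the order of the classes, only the modifications in the relevant balls. The resulting smooth map $\hat u$ equals $u^{\nu-1}$ in $B^p$, and equals $u$ outside $B(p,Rr(p))$. Near every point it coincides with one of $u^0,\ldots,u^{\nu-1}$. It therefore satisfies (a) and (\ref{range}) with the constant $K_{\nu-1}$.

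Let $(V,W)$ represent $\hat u$ in the chart at $p$. By Lemma \ref{chart}, we have $\|V\|_3+\|W\|_3\le C(\tau)$, and $-T(V,W)$ differs from the rescaled reduced deficit by $o(1)$ in $\C^2$. There are at most $C(n)$ relevant balls, and the changes between their normal coordinates are almost isometries. So (c) and (\ref{std}) give $[\nabla V]_\alpha\le CK_{\nu-1}$. In the case (II), the second components of the modifications contribute only $o(1)$ to this bound, as they carry an extra factor $\varepsilon$.

Take a nondecreasing smooth $\zeta$ with $\zeta=0$ on $[0,R]$ and $\zeta=1$ on $[R+1,\infty)$. Take $\chi\in\C_c^\infty(B_{R+2})$ equal to $1$ in $B_{R+1}$, and consider:
$$\big(\chi V,\ \chi W-\Lambda\zeta(|x|)x\big).$$
The bounds (\ref{std}) hold outside $B_R$, and $\sym\nabla(\zeta(|x|)x)\ge\zeta\,\Id$. For a large constant $\Lambda$, independent of $\tau$, this pair is thus a $(C,CK_{\nu-1})$-block. It has $\rho^2\le5$ in $B_2$.

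\smallskip
{\bf 4.} Apply Proposition \ref{step} to this block, and define $u^\nu$ in $B^p$ as the map represented by the new pair. We do so for every $p$ of class $\nu$.

The new pair has $\C^3$ norm at most $C(\tau)$, by (\ref{block}), (\ref{m}) and (\ref{christ}). So Lemma \ref{chart} (i) applies to it. Its deficit is bounded below by $c\tau\,\Id$, so the errors $o(1)$ are also small relative to the deficit. Statement (b) now follows from (\ref{m}). Statements (a) and (c) follow from (\ref{block}), provided that $C_2$ is large. This completes the induction.

\smallskip
{\bf 5.} Set $\tilde u=u^N$. Every point lies in some ball $B(p,r(p))$, so (b) gives $\varrho_N^2\le40\tau$ in $U$. Therefore:
$$0<D^N\le40\tau\varepsilon^2g\le q^{j+1}D_0,$$
which yields the first condition in (\ref{level}) at level $j+1$. By (\ref{range}), $\ell_N\ge cL^{-(N+1)/\alpha}\tau^{1/(2\alpha)}$. The other two conditions thus follow from (a), with $\lambda$ as in (\ref{ql}). Finally, (\ref{incr}) follows from (c).
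\end{proof}

\section{The critical exponent - a proof of Theorem \ref{main}.}\label{sec_main}

We define:
$$\alpha_*(n,k)=\sup\{\alpha\in(0,1);\ (U_\alpha)\mbox{ holds}\}.$$
We show in section \ref{sec_complete} that this set is nonempty. The number $\alpha_*$ depends only on $n$ and $k$, and part (ii) of Theorem \ref{main} is the contrapositive of Proposition \ref{unif}.

\medskip
\noindent{\bf Proof of Theorem \ref{main} (i).}
Let $u$ be $\beta$-adapted, where $\beta<\alpha_*$. Choose $\alpha>\beta$ for which $(U_\alpha)$ holds. Let $\kappa$ be twice the constant in the first inequality of (\ref{adapted}). By (\ref{ql}):
$$q^{1/2}\lambda^\beta=CL^{\beta(N+1)/\alpha}\,\tau^{(1-\beta/\alpha)/2}.$$
So we can fix $\tau$ for which:
\begin{equation}\label{contr}
q^{1/2}\lambda^\beta\le\tfrac12.
\end{equation}
Let $\bar\varepsilon\le1$ be the resulting threshold for $\rho_0$ in (\ref{small}).

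\smallskip
{\bf 1. Reducing the deficit.} Choose a smooth function $\chi$ of $\rho^2$, with values in $[0,1)$, such that $\chi=0$ where $\rho\le\bar\varepsilon/4$, and $(1-\chi^2)\rho^2\le\bar\varepsilon^2/2$ everywhere. Apply Lemma \ref{NK} in $U=M\setminus Z$, with $G=\D(u)$ and with a small error. We obtain a $\beta$-adapted subsolution $u_0$ which equals $u$ near $Z$ and has $\dist(u_0,u)<\eta/2$. Its deficit $D_0$ satisfies $D_0\ge\rho_0^2g/\kappa$ and $0<\rho_0\le\bar\varepsilon$ in $U$.

\smallskip
{\bf 2. The initial scale.} By (\ref{adapted}), the function $\rho_0^{1/\beta}$ is locally Lipschitz on $M$. Given a positive continuous function $c$ on $M$ and a constant $c_3>0$, put:
$$r_0(x)=\inf_{y\in M}\big\{c(y)\rho_0(y)^{1/\beta}+c_3\dist(x,y)\big\}.$$
This function is $c_3$-Lipschitz, it vanishes on $Z$, and $r_0\le c\rho_0^{1/\beta}$. On each compact subset of $M$ it is bounded below by a positive multiple of $\rho_0^{1/\beta}$. If $c_3$ and $c$ are small, then (\ref{adapted}) shows that $u_0$ is of level $0$ and that the last four quantities in (\ref{small}) are as small as required.

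\smallskip
{\bf 3. Induction on stages.} Proposition \ref{stage} yields maps $u_j$ of level $j$ in $U$, which we extend by $u$ on $Z$. The bounds (\ref{incr}) for $i=0,1$ are summable in $j$. So over compact subsets of $M$, the $1$-jets of all $u_j$ stay in compact sets known in advance, and one choice of $c$ serves all stages. Decreasing $c$, we also get $\sup_j\dist(u_j,u_0)\le\eta/2$.

By (\ref{incr}), each $u_{j+1}-u_j$ is $\C^1$ on $M$, with zero gradient on $Z$. On a compact coordinate ball we have $\varepsilon_j\le C(q^{1/2}\lambda^\beta)^jr_j^\beta$. Lemma \ref{holder}, with the exponent $\beta$ and the function $r_j$, together with (\ref{incr}) and (\ref{contr}), gives there:
$$[\nabla(u_{j+1}-u_j)]_\beta\le C2^{-j}.$$
Here $C$ depends on $\tau$ and on the ball, but not on $j$. Thus $u_j$ converges in $\C^{1,\beta}_{loc}(M)$ to a map $\bar u$. By (\ref{level}), $\D(\bar u)=0$ in $U$. On $Z$, the maps $\bar u$ and $u$ have the same $1$-jet, so $\D(\bar u)=0$ there as well.\qed

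\medskip
By Lemma \ref{NK}, any strict subsolution can be approximated in $\C^0$ by one whose deficit is almost a multiple of $g$. Such a map is adapted, with $Z=\emptyset$. Hence Theorem \ref{main} (i) contains the usual Nash-Kuiper density statement in $\C^{1,\alpha}$, for all $\alpha<\alpha_*$.

\section{Stages and the critical exponent - a proof of Theorem \ref{complete}.}\label{sec_complete}

\noindent{\bf Proof of Theorem \ref{complete}.}

{\bf 1. Existence of stages.} Let $\beta=1/(1+2\gamma)<\alpha_*$. Take $G_0=\Id$, $\theta_0=\frac12$ and $J=2$. Given $A$ and $b$, we run the iteration of section \ref{sec_main} for the problem (VK) on $\R^n$. We start from $u_0=(0,0)$, with $D_0=A$ and with a small constant $r_0$. No smallness of $\rho_0$ is needed here, and all thresholds are uniform in $A$ and $b$. The maps $u_j=(v_j,w_j)$ are uniformly bounded in $\C^1$. By (\ref{level}), (\ref{incr}) and (\ref{contr}):
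$$\|\D(u_j)\|_0\le Cq^j,\qquad\|v_j\|_2+\|w_j\|_2\le C(q^{1/2}\lambda)^j\le Cq^{-j\gamma}.$$
Choosing $j$ with $q^{-j}$ comparable to $\sigma$, we obtain (\ref{stagedef}).

It remains to prove that the existence of a $\gamma$-stage implies $(U_\alpha)$ for every $\alpha<1/(1+2\gamma)$.

\smallskip
{\bf 2. Two improvements of a stage.} First, the assumption that $A$ is close to $G_0$ can be replaced by $c\,\Id\le A\le C\,\Id$, with any fixed bounds on $A$ and $b$ in some $\C^{J'}$. Indeed, the corrugations of Lemma \ref{NK}, finite in number and of fixed frequencies, give $(v_1,w_1)$ with bounded derivatives and with deficit close to a small multiple of $G_0$. We rescale, apply the stage with $b+\nabla^2v_1$ in place of $b$, and add the two pairs by (\ref{oplus}). We may assume that $J'\ge2$.

Second, mollify the output $(v,w)$ at the scale $l=\sigma^{-\gamma-1/2}$. We use the commutator estimate of \cite[Lemma 1]{CDS}:
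$$\|(fg)*\varphi_l-(f*\varphi_l)(g*\varphi_l)\|_i\le Cl^{2-i}\|f\|_1\|g\|_1.$$
It shows that the mollified pair, and its error $\mathcal E=A+\langle b,v\rangle-T(v,w)$, satisfy:
\begin{equation}\label{better}
\|v\|_1+\|w\|_1\le C,\qquad\|\nabla^2v\|_i+\|\nabla^2w\|_i\le C\sigma^\gamma l^{-i},\qquad\|\mathcal E\|_i\le\frac C\sigma l^{-i}\qquad\forall i\le J'.
\end{equation}

\smallskip
{\bf 3. The iteration for a block.} Consider a $(\kappa,1)$-block. Apply Lemma \ref{smooth} with $G=D$, $\mu=\rho$, $K=\delta^{-2}$ and a small fixed $\delta$. This moves the block by no more than $(U_\alpha)$ allows. So we may assume that the last two bounds in (\ref{block}) hold for all $i\ge1$, with constants $C_i$ and with $\ell=\rho^{1/\alpha}$. The function $\rho$ remains bounded above and away from zero.

Put $q=C_3/\sigma$ and $\lambda=C_4/l$. We choose $C_3$ large, then $C_4$ large, then $\sigma$ large, and finally a constant $c_4$ small. Since $\alpha(1+2\gamma)<1$, we can ensure that $q^{1/2}\lambda^\alpha\le1$.

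Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $j\in\mathbb Z$ define:
$$\chi_j=\chi(\lambda^j\ell),\qquad r_j=c_4\lambda^{-j},\qquad a_j^2=\prod_{i<j}\big(1-(1-q)\chi_i^2\big),\qquad\omega_j=a_j\rho.$$
We have $\chi_j=0$ for very negative $j$, and $\chi_j=1$ near $\supp\chi_{j-1}$. Near each point, at most one factor in the product is nonconstant. Consequently, on the set $\{\lambda^j\ell\ge\frac12\}$:
\begin{equation}\label{slow}
r_j^i\big(|\nabla^i\chi_j|+|\nabla^i\log\omega_j|\big)\le C(\sigma,i)\,c_4\qquad\forall i\ge1.
\end{equation}

We construct smooth pairs $(V_j,W_j)$, with deficits $D_j$, which equal $(V,W)$ outside $\supp\chi_{j-1}$ and satisfy:
\begin{equation}\label{ind}
|\nabla^i(D_j-a_j^2D)|\le\frac{\omega_j^2}{8\kappa}r_j^{-i},\qquad|\nabla^{i+2}(V_j-V)|\le\omega_jr_j^{-1-i}\qquad\forall i\le J'.
\end{equation}
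For very negative $j$ we take $(V_j,W_j)=(V,W)$. Given $(V_j,W_j)$, consider the following fields as functions of $x/r_j$:
$$A=\omega_j^{-2}(D_j-qa_j^2D),\qquad b=r_j\omega_j^{-1}\nabla^2V_j.$$
We keep them on $\{\lambda^j\ell\ge1\}$, and join them to $\Id$ and $0$ by a cut-off in $\{\frac12\le\lambda^j\ell\le1\}$. By (\ref{slow}) and (\ref{ind}), they satisfy the assumptions of Step 2 with constants independent of $\sigma$. Take $(v,w)$ as in (\ref{better}) and define:
$$\phi_j=\chi_j\omega_jr_j\,v(x/r_j),\qquad\psi_j=\chi_j^2\omega_j^2r_j\,w(x/r_j),$$
$$(V_{j+1},W_{j+1})=(V_j,W_j)\oplus(\phi_j,\psi_j).$$
By (\ref{oplus}):
$$D_{j+1}=D_j-\chi_j^2\omega_j^2(A-\mathcal E)+\chi_j(1-\chi_j)\omega_j^2\langle b,v\rangle+\mathcal R,$$
where each term of $\mathcal R$ contains a derivative of $\chi_j\omega_j$. Where $\chi_j<1$, we have $a_j=1$ and $(V_j,W_j)=(V,W)$. Therefore $D_j-\chi_j^2\omega_j^2A=a_{j+1}^2D$ everywhere. For the same reason, $b$ and its rescaled derivatives are $\mathcal O(c_4)$ where $0<\chi_j<1$. Using (\ref{better}) and (\ref{slow}), we get for small $c_4$:
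$$|\nabla^i(D_{j+1}-a_{j+1}^2D)|\le\frac C\sigma\omega_j^2(lr_j)^{-i},\qquad|\nabla^{i+2}\phi_j|\le C\sigma^\gamma\omega_jr_j^{-1}(lr_j)^{-i}.$$
Since $\omega_{j+1}\ge q^{1/2}\omega_j$, the choice of $C_3$ and $C_4$ gives (\ref{ind}) for $j+1$.

\smallskip
{\bf 4. Convergence.} From now on the constants may depend on $\sigma$ and $c_4$. On $\supp\chi_j$, at least $\log_\lambda(\lambda^j\ell)-2$ factors of $a_j^2$ are equal to $q$. So there $a_j\le C(\lambda^j\ell)^{-\alpha}$, that is $\omega_j\le C\lambda^{-j\alpha}$. It follows that:
$$|\nabla^i\phi_j|\le C\lambda^{-j(1+\alpha-i)},\qquad|\nabla^i\psi_j|\le C\lambda^{-j(1+2\alpha-i)}\qquad\forall i=0,1,2,$$
and both fields vanish where $\ell<\lambda^{-j}$. Hence $(V_j,W_j)$ converges in $\C^1_{loc}$ to a pair $(V,W)\oplus(\phi,\psi)$ with zero deficit, where:
$$\phi=\sum_j\phi_j,\qquad\psi=\sum_j\big(\psi_j-(\nabla V_j-\nabla V)^T\phi_j\big).$$
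Summing over $\lambda^{-j}\le\ell$, we get $|\phi|+\ell|\nabla\phi|\le C\rho\ell$ and $|\psi|\le C\rho^2\ell$. Splitting the sum at $\lambda^{-j}=|x-y|$, we get $|\nabla\phi(x)-\nabla\phi(y)|\le C|x-y|^\alpha$. This proves $(U_\alpha)$.\qed

\medskip
The classical stage of \cite{CDS,LP}, made of $n(n+1)/2$ corrugations with frequencies $\sigma,\sigma^2,\ldots$, is a $\gamma$-stage with $\gamma=n(n+1)/2$. Steps 2-4 thus show that $\alpha_*>0$.

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}

{\bf 1.} Inauen and Lewicka \cite{IL} verify their condition (STA0) for the constructions of \cite{L} and \cite{CHIL}. After rescaling, it gives (\ref{stagedef}) on every ball, with constants independent of the ball. Compactness and mollification then give it on $\R^n$. The first construction has $\gamma=\frac{n(n+1)}{2k}$. The second has arbitrarily small $\gamma$ for $k=\frac{n(n-1)}2+1$, hence also for larger $k$. This proves the last two assertions.

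\smallskip
{\bf 2.} Let $n=2$ and $k=1$. We check that the construction of Cao, Hirsch and Inauen \cite{CHI2} is a $\gamma$-stage with $\gamma=1+2/m$, for every integer $m\ge1$. Put:
$$\xi_1=e_1,\qquad\xi_2=\frac{e_1+e_2}{\sqrt2},\qquad\xi_3=e_2,\qquad G_0=\sum_i\xi_i\otimes\xi_i,\qquad\mu=\sigma^{1/m}.$$
We may assume that $\mu$ is large. Iterating $m$ times, as in \cite{Kallen}, we find amplitudes $a_i$ close to $1$ and with bounded derivatives, such that:
$$A=\sum_{i=1}^3a_i^2\xi_i\otimes\xi_i+\sum_{i=1}^2\mu^{-2i}\nabla a_i\otimes\nabla a_i+\mathcal O(\mu^{-m}).$$
With $s=\lambda\langle x,\xi\rangle$, the corrugation $\phi=\frac{2a}\lambda\sin s$, $\psi=-\frac{a^2}{2\lambda}\sin(2s)\,\xi$ satisfies:
\begin{equation*}
\begin{split}
T(\phi,\psi)-b\phi={}&a^2\xi\otimes\xi+\frac{\nabla a\otimes\nabla a}{\lambda^2}\\
&+\frac{a\sin2s}\lambda\sym(\xi\otimes\nabla a)-\frac{\cos2s}{\lambda^2}\nabla a\otimes\nabla a-\frac{2a\sin s}\lambda\,b.
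\end{split}
\end{equation*}
We add it by (\ref{oplus}) with $(a,\xi,\lambda)=(a_i,\xi_i,\mu^i)$ for $i=1,2$. Each time, $b$ is increased by the Hessian of the previous corrugations.

For $i=1,2$, every symmetric matrix has the form $\sym(y\otimes\xi_i)+f\,e_2\otimes e_2$. So we can integrate the oscillatory terms by parts $m$ times, gaining a factor $\mu$ each time. They become a symmetric gradient, which we subtract from $w$, plus a multiple of $e_2\otimes e_2$ of size $\mathcal O(1/\mu)$, plus $\mathcal O(\mu^{-m})$. The deficit is now $a^2e_2\otimes e_2+\mathcal O(\mu^{-m})$, where $a\ge\frac12$ and $\|a\|_i\le C\mu^{2i}$. A last corrugation, with $\xi=e_2$ and $\lambda=\mu^{m+2}$, gives (\ref{stagedef}). Hence $\alpha_*(2,1)\ge\frac13$.

\smallskip
{\bf 3.} For large $\Lambda$, the pair $(|x|^2,-\Lambda x)$ is an adapted subsolution of $T(v,w)=0$ in $B_2\subset\R^2$. If $\alpha_*(2,1)>\frac23$, then Theorem \ref{main} (i) gives a solution $v\in\C^{1,\alpha}(\bar B_1)$ of $\Det\nabla^2v=0$, with $\alpha>\frac23$ and $|v-|x|^2|<\frac14$. By \cite[Theorem 1.3]{LP}, $v$ is developable. It therefore attains its minimum over $\bar B_1$ on $\partial B_1$, which is a contradiction.\qed

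\section{Rigidity in the two systems - a proof of Theorem \ref{rigid}.}

In the flat case the two systems are related exactly, without any blow-up. We use the classical passage from two isometric surfaces to their mean surface and their difference, see \cite{Pog}.

\medskip
\noindent{\bf Proof of Theorem \ref{rigid}.}
Write the points of $\R^3$ as $(u',u'')\in\R^2\times\R$. Consider the linear automorphism of $\R^5$ given by:
$$(x,u',u'')\mapsto(X,w,v)=\Big(\frac{x+u'}2,\ u'-x,\ u''\Big).$$
It satisfies:
\begin{equation}\label{null}
|du'|^2+|du''|^2-|dx|^2=|dv|^2+2\langle dX,dw\rangle.
\end{equation}
The left hand side vanishes on the graph of $u$ exactly when $u$ is isometric. The right hand side vanishes on the graph of $(w,v)$ exactly when $T(v,w)=0$.

Let $u$ be a $\C^{1,\alpha}$ isometric immersion. After a rotation, $\nabla u'=\Id$ at any given point. Near this point, $x\mapsto X$ is a $\C^{1,\alpha}$ diffeomorphism. By (\ref{null}), the graph of $u$ is carried to the graph of a $\C^{1,\alpha}$ solution of $T(v,w)=0$. In particular, $\Det\nabla^2v=0$.

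Conversely, let $v\in\C^{1,\alpha}$ solve $\Det\nabla^2v=0$. Locally there is $w$ with $T(v,w)=0$, and $w\in\C^{1,\alpha}$ by the Schauder estimates. The map $x=X-w/2$ has $\sym\nabla x=\Id+\frac14\nabla v\otimes\nabla v>0$, so it is a local $\C^{1,\alpha}$ diffeomorphism. By (\ref{null}), the graph of $(w,v)$ is locally the image of the graph of a $\C^{1,\alpha}$ isometric immersion.

A linear automorphism preserves the planar pieces of a graph, and the segments along which its tangent plane is constant. So $u$ is locally developable if and only if the pair $(v,w)$ is. It remains to see that developability of $v$ implies that of $(v,w)$. Where $v$ is affine, $w$ is affine too.

Suppose now that $\nabla v$ is constant on a segment. By (\ref{symm}) and a rigid motion, we may assume that the segment lies on the axis $X_2=0$ and that $\nabla v=0$ on it. We need to show that $\partial_1w_2=-\partial_2w_1$ is constant on the segment. On the axis $w_1$ is constant, while $\partial_1w_1=-\frac12(\partial_1v)^2\le0$ everywhere. For $s<t$, the function $X_2\mapsto w_1(t,X_2)-w_1(s,X_2)$ thus has a maximum at $X_2=0$. Hence $\partial_2w_1(t,0)=\partial_2w_1(s,0)$, which completes the proof.\qed

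\begin{thebibliography}{99}

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, \emph{$C^{1,\frac13-}$ very weak solutions to the two dimensional Monge-Amp\`ere equation}, arXiv:2310.06693.

\bibitem{CHI2} W. Cao, J. Hirsch and D. Inauen, \emph{A Nash-Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem{CHIL} W. Cao, J. Hirsch, D. Inauen and M. Lewicka, \emph{Full flexibility of the Monge-Amp\`ere system in codimension $d_*-d+1$}, arXiv:2603.28909.

\bibitem{CS1} W. Cao and L. Sz\'ekelyhidi Jr., \emph{Very weak solutions to the two-dimensional Monge-Amp\`ere equation}, Sci. China Math. 62 (2019).

\bibitem{CS2} W. Cao and L. Sz\'ekelyhidi Jr., \emph{$C^{1,\alpha}$ isometric extensions}, arXiv:1806.07335.

\bibitem{CS3} W. Cao and L. Sz\'ekelyhidi Jr., \emph{Global Nash-Kuiper theorem for compact manifolds}, arXiv:1906.08608.

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, arXiv:0905.0370.

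\bibitem{DH} J.-P. Daniel and P. Hornung, \emph{$C^{1,\alpha}$ $h$-principle for von K\'arm\'an constraints}, arXiv:1704.00273.

\bibitem{DI} C. De Lellis and D. Inauen, \emph{$C^{1,\alpha}$ isometric embeddings of polar caps}, Adv. Math. 363 (2020).

\bibitem{DIS} C. De Lellis, D. Inauen and L. Sz\'ekelyhidi Jr., \emph{A Nash-Kuiper theorem for $C^{1,\frac15-\delta}$ immersions of surfaces in 3 dimensions}, Rev. Mat. Iberoam. 34 (2018).

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Gromov2} M. Gromov, \emph{Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. 54 (2017).

\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{IL} D. Inauen and M. Lewicka, \emph{Flexibility for the Monge-Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

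\bibitem{Kallen} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978).

\bibitem{Kuiper} N. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955).

\bibitem{L} M. Lewicka, \emph{The Monge-Amp\`ere system: convex integration in arbitrary dimension and codimension}, SIAM J. Math. Anal. 57 (2025).

\bibitem{LP} M. Lewicka and M. R. Pakzad, \emph{Convex integration for the Monge-Amp\`ere equation in two dimensions}, Anal. PDE 10 (2017); arXiv:1508.01362.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{Pog} A. V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.

\end{thebibliography}

\end{document}
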